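\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{definition}{Definition}
\newtheorem*{notation}{Notation}
\def\F{{\mathbb F}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\LL{{\mathcal L}}
\def\OO{{\mathcal O}}
\def\BB{{\mathcal B}}
\def\EE{{\mathcal E}}
\def\QQ{{\mathcal Q}}
\def\ZZ{{\mathcal Z}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\GL}{GL}
\def\ur{{\rm ur}}

\begin{document}

\title{Almost every $j$-invariant has a twist of rank 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
T.~and V.~Dokchitser conjectured that each elliptic curve over $\Q$ has a
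quadratic twist whose rank is exactly 2. We prove this for 100\% of
$j$-invariants, ordered by height. Among the $\asymp H^{5/6}$ curves of naive
height at most $H$, we prove it for $\gg H^{5/6}/\sqrt{\log H}$. Neither the
parity conjecture nor the finiteness of Tate-Shafarevich groups is assumed.
\end{abstract}

\maketitle

In their study of local formulae for the rank, T.~and V.~Dokchitser use two
conjectures on quadratic twists of an elliptic curve $E/\Q$. The first is
Goldfeld's conjecture, by which almost all twists have rank 0 or 1; a proof has
now been announced \cite{OAG}, following Smith's work \cite{Smi}. The second
\cite[Conj.~12]{DD} concerns the remaining set of density zero, and asserts that
some twist has Mordell-Weil rank exactly 2. For $j\ne0,1728$ this is a property
of the $j$-invariant. We show that it holds for almost all $j\in\Q$
(Theorem~\ref{main}). We also obtain the optimal exponent when curves are
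counted by naive height (Theorem~\ref{naive}).

For $j\ne0,1728$, twists of rank at least 2 were constructed by Mestre
\cite{Mes}, see also \cite{ST}. The difficulty is to bound the rank from above
in such a sparse family. Zywina \cite{Zyw} found infinitely many curves of rank
exactly 2, and Achenjang and Woo \cite{AW} found curves with infinitely many
twists of rank exactly 2. These curves have a rational point of order 2, so
their $j$-invariants have density zero.

Like those authors, and Koymans and Pagano \cite{KP}, we combine 2-descent with
prime values of polynomials. Mestre's twisting parameter is $r^2+s^2$ times a
form of degree 12. We make the first factor a square times a few small primes,
which remove the Selmer group in the manner of Mazur and Rubin \cite{MR}. If the
second factor is essentially prime, only the two known points survive. That
factor is linear in the numerator and denominator of $j$, so its prime values
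can be found on average, as in the work of Skorobogatov and Sofos \cite{SkS}.
The averaging has room for only a few auxiliary primes. We therefore also have
to bound the 2-torsion in the class groups of a pencil of cubic fields
(Lemma~\ref{class}).

We do not prove the conjecture for every curve, see Remark~\ref{every}. One
input is a recent preprint: OpenAI's theorem \cite{OAQ} that
\begin{equation}\label{qrh}
  \text{no Dirichlet $L$-function has a zero with real part $>7/8$.}
\end{equation}

\section{Most twist classes contain a curve of rank 2}

\begin{theorem}\label{main}
Among the $\asymp X^2$ rational numbers $j$ of height at most $X$, all but
$O(X^2/\log X)$ have the following property. Every elliptic curve over $\Q$ with
invariant $j$ has a quadratic twist of Mordell-Weil rank 2 whose
Tate-Shafarevich group has no 2-torsion.
\end{theorem}

\begin{theorem}\label{naive}
Consider the curves $y^2=x^3+Ax+B$ in minimal short Weierstrass form such that
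$\max(4|A|^3,27B^2)\le H$ and $-A$ is a non-zero norm from $\Q(\sqrt{-3})$.
There are $\asymp H^{5/6}/\sqrt{\log H}$ of them, and all but
$O(H^{5/6}/\log H)$ have a twist as in Theorem~\ref{main}.
\end{theorem}

\begin{notation}
Throughout, $X$ is large and $\LL=\log X$. A positive integer is {\em small} if
it is at most $\exp(\LL^{1/10})$. We use the increasing scales
$$
  Y=e^{\LL^{1/4}},\quad Y'=e^{\LL^{1/3}},\quad Z=e^{\LL^{2/5}},\quad
  W=e^{\LL^{9/20}},\quad R=e^{\LL^{1/2}}.
$$
For a separable monic cubic $f$, write $E_d$ for the curve $dy^2=f(x)$. These
curves share one 2-torsion module $E[2]$. The {\em Kummer image} of $E_d$ at a
place $p$ is the image of $E_d(\Q_p)$ in $H^1(\Q_p,E[2])$. The subgroup of
unramified classes is denoted $H^1_\ur(\Q_p,E[2])$.
\end{notation}

\begin{definition}
A {\em descent datum} consists of
\begin{itemize}
\item a monic cubic $f\in\Q[x]$ with Galois group $S_3$;
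\item a finite set of places $T\ni2,\infty$ such that $f\in\Z_p[x]$ and
$\ord_p\disc f\le1$ for all $p\notin T$;
\item an element $d_p\in\Q_p^\times$ for each $p\in T$.
\end{itemize}
Its Selmer group $S\subset H^1(\Q,E[2])$ consists of the classes that are
unramified outside $T$ and lie in the Kummer image of $E_{d_p}$ at each
$p\in T$. Distinct primes $q_1,\dots,q_k\notin T$ {\em detect} $S$ if they do
not divide $\disc f$, their Frobenius elements in $S_3$ are transpositions, and
$$
  S\longrightarrow\bigoplus_i H^1_\ur(\Q_{q_i},E[2])\cong\F_2^k
$$
is an isomorphism.
\end{definition}

\begin{lemma}\label{descent}
Suppose $q_1,\dots,q_k$ detect $S$, and $d\in\Q^\times$ satisfies the following.
\begin{enumerate}
\item $E_d$ and $E_{d_p}$ have the same Kummer image at each $p\in T$.
\item Outside $T$, the valuation of $d$ is odd exactly at $q_1,\dots,q_k$ and at
one further prime $P$, which does not divide $\disc f$.
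\item $E_d$ has two rational points whose $x$-coordinates are $P$-integral and
distinct modulo $P$.
\end{enumerate}
Then these points give a basis of $\Sel_2E_d$. Hence $E_d$ has rank 2 and its
Tate-Shafarevich group has no 2-torsion.
\end{lemma}

\begin{proof}
Kummer images are isotropic for the local Tate pairing. At an odd prime with
Tamagawa number 1 the Kummer image is $H^1_\ur$ \cite[\S3]{ScS}. This applies at
$p\notin T$ to every twist by an element of even valuation. For a ramified twist
of a curve with good reduction at an odd prime, the Kummer image meets $H^1_\ur$
trivially \cite[Lemma~2.11]{MR}. This applies to $E_d$ at the $q_i$.

Let $x_1,x_2$ be the $x$-coordinates in (3). Since $\ord_Pf(x_i)$ is odd, they
reduce to roots of $f$. So $f$ splits over $\Q_P$, with roots $e_1\equiv x_1$,
$e_2\equiv x_2$ and $e_3$. The Kummer map is $(x,y)\mapsto(d(x-e_i))_i$, and the
two points have valuation vectors $(0,1,1)$ and $(1,0,1)$ modulo 2. They
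therefore give a basis of the Kummer image at $P$, which has order 4.

It remains to show that a class $s\in\Sel_2E_d$ which is trivial at $P$ is zero.
Away from the $q_i$ it satisfies the conditions defining $S$. Choose $c\in S$
non-trivial at $q_i$ and trivial at the other $q_j$. The local pairings of $s$
with $c$ sum to zero and vanish away from $q_i$, so the one at $q_i$ vanishes
too. At $q_i$ the class $c$ spans $H^1_\ur$, which is its own orthogonal
complement. Thus $s$ is unramified at $q_i$, and hence trivial there. This holds
for all $i$, so $s\in S$ and $s=0$.
\end{proof}

\begin{lemma}\label{cheb}
Fix $C>0$. There is a set $\EE$ of $O(X^{1/10})$ quadratic fields with the
following property. Take a descent datum with $|T|\le C\log\LL$, such that
$\Q(\sqrt{\disc f})$ is ramified at some prime outside $T$ and is not in $\EE$.
Let $m\le X^C$ be a positive integer divisible by the primes in $T$ and by the
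other primes dividing $\disc f$. Then $S$ is detected by primes
$q_i\le\LL^{O(1)}$ that do not divide $m$ and are squares in $\Q_p$ for all
$p\in T$.
\end{lemma}

\begin{proof}
Let $0\ne c\in S$. As $E[2]$ is irreducible and $H^1(S_3,E[2])=0$, the class $c$
defines a Galois extension $F/\Q$ with group $E[2]\rtimes S_3=S_4$. It is
unramified outside $m$, so its discriminant is $X^{O(1)}$. Suppose $q\nmid m$
and $\Frob_q$ is a 4-cycle. Then $\Frob_q$ is a transposition in $S_3$, and its
affine action on $E[2]$ has no fixed point, so $c$ is non-trivial at $q$.

The indicator function of the 4-cycles is
$\frac14(1-\sgn-\Tr\rho+\Tr\rho')$, where $\rho$ is the standard 3-dimensional
representation and $\rho'=\rho\otimes\sgn$. Next, $q$ is a square at all
$p\in T$ exactly when $\chi(q)=1$ for all Dirichlet characters $\chi$ of order
at most 2 that are unramified outside $T$. These form a group of order
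$\LL^{O(1)}$, which does not contain $\sgn$.

The representations $\rho\otimes\chi$ and $\rho'\otimes\chi$ are irreducible and
induced from a cubic field, so they are cuspidal automorphic on $\GL_3$
\cite[\S14]{JPSS}. Over all possible data there are $X^{O(1)}$ of them. They
have conductor $X^{O(1)}$, satisfy the Ramanujan bound and have finitely many
infinity types. For such a family, the zero density theorem of Kowalski and
Michel \cite[Thm.~2]{KM} gives a fixed $\eta\in(0,\frac18)$ such that all but
$O(X^{1/10})$ members have no zero $\beta+i\gamma$ with $\beta\ge1-\eta$ and
$|\gamma|\le X^\eta$. Each member determines $F$, through its projective kernel.
Let $\EE$ consist of the quadratic subfields of the exceptional $F$.

For the remaining $F$, the explicit formula and \eqref{qrh} give
$$
  \sum_{q\le x,\ q\nmid m}\chi(q)\Tr\sigma(\Frob_q)\log q\ll x^{1-\eta}\LL^3
  \qquad(x\le X^\eta)
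$$
for $\sigma\in\{1,\sgn,\rho,\rho'\}$, unless $\sigma$ and $\chi$ are both
trivial. Taking $x$ to be a large power of $\LL$, we find a prime $q\le x$ of
the required kind at which $c$ is non-trivial. Now repeat with a non-zero class
that is trivial at all the primes chosen so far. Each step lowers the dimension
of the space of such classes by one.
\end{proof}

From now on $\OO$ is $\Z[i]$ or $\Z[\zeta_3]$, identified with $\Z^2$. An
element is {\em primitive} if no rational prime divides it.

\begin{lemma}\label{pi}
Let $6\mid M$, and let $q_1,\dots,q_k\nmid M$ be distinct primes that are
squares in $\Q_p$ for all $p\mid M$. There are $\pi\in\OO$ of norm
$q_1\cdots q_k$ and an invertible class $z_0$ modulo $M'=Mq_1\cdots q_k$ with
the following property. For each primitive $z\equiv z_0$, the element
$w=\pi z^2$ is coprime to $\bar w$ and is congruent modulo $M$ to a rational
integer prime to $M$.
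\end{lemma}

\begin{proof}
The $q_i$ are $1$ modulo $24$, so they split in $\OO$, and some $\pi$ has the
required norm. For $p\mid M$ write $\pi\bar\pi=r_p^2$ with $r_p\in\Z_p^\times$.
By Hilbert 90, $\pi/r_p=\bar z_p/z_p$ for some $z_p$, and then
$\pi z_p^2\in\Q_p$. If $p$ is unramified, $z_p$ can be scaled to be a unit. At
the one ramified prime the same is true after multiplying $\pi$ by a root of
unity, because $\bar\varpi/\varpi$ is a root of unity for $\varpi=1+i$ and for
$\varpi=\sqrt{-3}$. Take $z_0$ close to the $z_p$ and congruent to 1 modulo the
$q_i$. Then $z$ is coprime to $\bar z$ and $\bar\pi$, so $w$ is coprime to
$\bar w$.
\end{proof}

We now state the two analytic ingredients, which are proved in
\S\ref{sprimes} and \S\ref{sclass}.

\begin{definition}
Let $M'$ be small and divisible by all primes up to 23. A {\em window} modulo
$M'$ is the set $\ZZ$ of primitive $z\in\OO$ with $|z|\le Z$ that lie in a given
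invertible class modulo $M'$ and in a given sector of angle $\LL^{-2}$.
\end{definition}

\begin{lemma}\label{primes}
Let $(\nu,e)$ be $(1,1)$ or $(2,3)$. Let $\BB$ be the set of
$(\alpha,b)\in\Z^\nu\times\Z$ with $\|\alpha\|_\infty\le3X$ and $|b|\le3X^e$.
Let $\ZZ$ be a window modulo $M'$, and
$$
  L_z(\alpha,b)=N_z\,b+C_z(\alpha)
$$
a polynomial over $\Z[1/M']$, homogeneous in $z$ of degree 12 or 24, where $C_z$
is homogeneous in $\alpha$ of degree $e$. Suppose that for every $z\in\ZZ$,
\begin{itemize}
\item $N_z$ is an integer in $[1,W]$;
\item the coefficients of $C_z$ are integers of size $O(N_z)$, and their gcd is
prime to $N_z$;
\item $L_z$ is proportional to $L_{z'}$ for only $O(1)$ elements $z'\in\ZZ$.
\end{itemize}
Call $(\alpha,b)$ admissible if $L_z(\alpha,b)$ is prime to $M'$ for all
$z\in\ZZ$ and, as a form in $z$, is non-zero modulo every prime $p\nmid M'$.
Then for all but $O(|\BB|Y^{-1/4})$ admissible $(\alpha,b)\in\BB$, the numbers
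$|L_z(\alpha,b)|$ with $z\in\ZZ$ include at least $Z^{1/2}$ distinct primes.
\end{lemma}

\begin{definition}
Let $t=u/v$ be in lowest terms, with $|u|\le X$ and $0<v\le X$. Call $t$
{\em typical} if each of $|u|$, $v$ and $|4u+27v|$ is at least $X/\LL$, has
powerful part at most $\LL^2$ and has at most $3\log\LL$ prime factors.
\end{definition}

All but $O(X^2/\LL)$ values of $t$ are typical; for the last condition use
$\sum_{n\le X}2^{\omega(n)}\ll X\LL$. For typical $t$ the cubic
$$
  f=x^3+t(x+1),\qquad\disc f=-u^2(4u+27v)/v^3,
$$
is Eisenstein at some prime, and its discriminant has valuation 1 at some prime
$p>23$. So its Galois group is $S_3$. Let $K_t$ be the cubic field it defines,
and $\Gamma_t\subset K_t^\times/K_t^{\times2}$ the group of classes with even
valuation at every prime.

\begin{lemma}\label{class}
The sum of $|\Gamma_t|$ over typical $t$ is at most $X^2\LL^{O(1)}$.
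\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}.]
The curve $y^2=f(x)$ has $j=6912t/(4t+27)$, so $j$ and $t$ have comparable
heights. It suffices to find a suitable $E_d$ for all but $O(X^2/\LL)$
typical $t$.

{\em The auxiliary primes.}
Let $\Sigma$ consist of the primes up to 23 and those whose square divides
$uv(4u+27v)$. Let $T=\Sigma\cup\{p\mid uv\}\cup\{\infty\}$. Put $d_p=-1$ for
$p\in\Sigma\cup\{\infty\}$, and $d_p=-t$ for the other $p\in T$. This is a
descent datum with $|T|\ll\log\LL$.

Under the injection $H^1(\Q,E[2])\to K_t^\times/K_t^{\times2}$, the classes in
$S$ have even valuation outside $T$. So $\dim S\le\dim\Gamma_t+3|T|$. By
Lemma~\ref{class}, after discarding $O(X^2/\LL)$ values of $t$ we have
$\dim S\ll\log\LL$. A given field $\Q(\sqrt{\disc f})$ occurs for $O(X^{3/2})$
values of $t$, since it and $v$ determine the square class of $4u+27v$. So we
may also assume that this field is not in $\EE$. Lemma~\ref{cheb} then provides
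$q_1,\dots,q_k$ detecting $S$, with product $\exp(O((\log\LL)^2))$.

Put
$$
  D=\prod_{p\in\Sigma}p^{\ord_pv},\qquad M=D\prod_{p\in\Sigma}p^3.
$$
Take $\pi,z_0,M'$ from Lemma~\ref{pi} with $\OO=\Z[i]$, so $M'$ is small. Let
$\ZZ$ be a window in the class $z_0$ on which $|\arg\pi z^2|\le\LL^{-2}$, its
sector depending only on $\pi$.

{\em The twists.}
For $z\in\ZZ$ write $\pi z^2=r+si$. Then $\gcd(r,s)=1$ and $M\mid s$. Set
$$
  N=r^2+s^2,\quad U=r^4+r^2s^2+s^4,\quad V=r^2s^2N,\quad d=-N(U^3+tV^2).
$$
Here $N=q_1\cdots q_k|z|^4$ and $\gcd(U,V)=1$. If $rs\ne0$, substitution shows
that $E_d$ has Mestre's two points
$$
  \Bigl(\frac{-U}{r^2N},\frac1{r^3N^2}\Bigr),\qquad
  \Bigl(\frac{-U}{s^2N},\frac1{s^3N^2}\Bigr).
$$

{\em A prime value.}
Apply Lemma~\ref{primes} with $(\nu,e)=(1,1)$ and
$$
  L_z(\alpha,b)=U^3b+(V^2/D)\alpha.
$$
The first two hypotheses are clear. The third holds because $V^2/U^3$ is a
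non-constant rational function of the slope of $z$, of degree at most 24.

The point $(\alpha,b)=(u,v/D)$ is admissible. Indeed, here
$L_z=(v/D)(U^3+tV^2)$. This is a unit at $p\in\Sigma$ and at each $q_i$, since
there $tV^2\equiv0$ while $U$ and $v/D$ are units. For $p\nmid M'$, the form
$vU^3+uV^2$ in $r,s$ is non-zero modulo $p$, and it remains so after the
substitution $r+si=\pi z^2$.

The family $L_z$ and the window depend only on $(\pi,M,D,z_0)$, for which there
are $\exp(O(\LL^{1/10}))$ possibilities. So the exceptional sets of
Lemma~\ref{primes} together account for $O(X^2Y^{-1/5})$ values of $t$. For
every other $t$ we can choose $z$ so that $P=|L_z(u,v/D)|$ is a prime not
dividing $uv(4u+27v)$.

{\em The descent.}
We check the conditions of Lemma~\ref{descent}, beginning with (1).
\begin{itemize}
\item For $p\in\Sigma$ we have $d\equiv-r^{14}$ modulo $p^3$, so $-d$ is a
square in $\Q_p$.
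\item At $\infty$ we have $|t|\le\LL$ and $V^2/U^3\ll\LL^{-8}$, so $d<0$.
\item If $p\mid u$ and $p\notin\Sigma$, then $f$ is Eisenstein and
$H^1(\Q_p,E[2])=0$.
\item If $p\mid v$ and $p\notin\Sigma$, then $p\nmid V$ because $p\ne P$. So
$U^3+tV^2$ lies in the square class of $t$. As $N$ is a square in $\Q_p$, the
class of $d$ is that of $-t$.
\end{itemize}
Condition (2) follows from $d=-NPD/v$. Finally, $P\nmid UV$, since $P$ divides
$vU^3+uV^2$ but not $uv$. So $rs\ne0$ and both $x$-coordinates are $P$-integral.
If they were congruent, then $r^2\equiv s^2$ and
$0\equiv vU^3+uV^2\equiv(27v+4u)r^{12}$ modulo $P$, which is false. This
gives (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{naive}.]
The count of curves follows from Landau's theorem on the number of norms.
Twisting by 3 turns a curve $E$ of the family into $y^2=f(x)$ with
$$
  f=x^3-3nx+c,\qquad\disc f=27(4n^3-c^2).
$$
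Here $c=27B$, and $n=-3A$ is the norm of some $\alpha\in\OO=\Z[\zeta_3]$, which
we fix. We have $|\alpha|\le X$ and $|c|\le X^3$ with $X\asymp H^{1/6}$. We may
discard $O(X^5/\LL)$ curves.

{\em Square factors.}
Let $\Sigma$ consist of the primes up to 23 and those whose square divides
$4n^3-c^2$. We claim that we may assume $\prod_{p\in\Sigma}p\ll\LL^4$. Recall
the standard consequence of the divisor bound that, for given $n$ and $\kappa$,
only $O(X^\epsilon)$ of our $c$ make $4n^3-c^2$ equal to $\kappa$ times a
square. This shows that $O(X^{4+\epsilon})$ curves have a prime $p>X^2$ in
$\Sigma$.

A prime $X<p\le X^2$ leaves $O(1+X^3/p^2)$ values of $c$ if $p\nmid n$, and
$O(X^2)$ values if $p\mid n$. These primes account for $O(X^4)$ curves.

For $p>23$ the congruence $c^2\equiv4n^3$ has at most $2p^2\le p^{9/4}$
solutions modulo $p^2$. So for a squarefree $m\le X$ composed of such primes,
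$m^2$ divides $O(X^5m^{-7/4})$ of the discriminants. Summing over $m>\LL^2$
proves the claim.

{\em The auxiliary primes.}
The cubic $f$ is reducible for $O(X^3)$ curves, and each square class of
$\disc f$ occurs for $O(X^{2+\epsilon})$ curves. So we may assume that $f$ has
group $S_3$, and that $\Q(\sqrt{\disc f})$ is ramified at a prime outside
$\Sigma$ and is not in $\EE$. Put $d_0=c+\Tr\alpha^3$. Counting values of $c$
for each $\alpha$, we may assume that $|d_0|\ge X^3/\LL$ and that
$p^{\ord_pd_0}\le\LL^{10}$ for all $p\ll\LL^4$. The average of $|\Sel_2E|$ over
all curves ordered by naive height is 3 \cite{BS}, so we may assume
$|\Sel_2E|\le\LL$.

Take $T=\Sigma\cup\{\infty\}$ and $d_p=d_0$ for all $p\in T$. The classes in $S$
that are trivial on $T$ lie in $\Sel_2E$, so $\dim S\ll\log\LL$.
Lemma~\ref{cheb} gives primes $q_i\nmid n$ detecting $S$. Put
$D=\prod_{p\in\Sigma}p^{\ord_pd_0}$, and define $M,\pi,z_0,M',\ZZ$ from it as in
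the previous proof, now with $\OO=\Z[\zeta_3]$. Again $M'$ is small.

{\em The twists.}
For $z\in\ZZ$ put $w=\pi z^2$, $N=w\bar w$, $\xi=w/\bar w$ and
$$
  d=c+\Tr(\alpha^3\xi^3),\qquad x_i=\Tr(\alpha\xi\zeta_3^i)\quad(i=1,2,3).
$$
Then $f-d=\prod_i(x-x_i)$, so the points $(x_i,1)$ lie on $E_d$. Since
$\xi\equiv1$ modulo $M$ and $|\xi-1|\ll\LL^{-2}$, the quotient $d/d_0$ is a
square at every place in $T$.

{\em A prime value.}
Apply Lemma~\ref{primes} with $(\nu,e)=(2,3)$ and
$$
  L_z(\alpha,b)=N^3b+\Tr\bigl(\alpha^3(w^6-N^3)\bigr)/D.
$$
The coefficients are integers of size $O(N^3)$. Modulo a prime of $\OO$ dividing
$w$ we have $DL_z\equiv\bar\alpha^3\bar w^6$, so their gcd is prime to $N$.
Proportional forms have the same $\xi^3$, which leaves $O(1)$ choices of $z$.

Our curve corresponds to the point $(\alpha,d_0/D)$, at which $L_z=N^3d/D$. This
is a unit on $\Sigma$, and at the $q_i$ because $q_i\nmid n$. For $p\nmid M'$,
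the coefficients of $(z\bar z)^6$, $z^{12}$ and $\bar z^{12}$ are unit multiples
of $c$, $\alpha^3$ and $\bar\alpha^3$. They do not all vanish modulo $p$, as
$p\notin\Sigma$. So the point is admissible.

Summing over $(\pi,M,D,z_0)$ as before, for all but $O(X^5Y^{-1/5})$ curves some
$P=|N^3d/D|$ is a prime not dividing $n\disc f$. The congruence for $DL_z$ shows
that $P\nmid N$. Hence the $x_i$ are $P$-integral and reduce to the three
distinct roots of $f$. Lemma~\ref{descent} completes the proof.
\end{proof}

\section{Almost all of the forms take prime values}\label{sprimes}

\begin{notation}
Let $\Lambda(n)=\log|n|$ if $|n|$ is prime, and $\Lambda(n)=0$ otherwise. Write
$c_q$ for the Ramanujan sum and $\mathbf e(x)=\exp(2\pi ix)$. For a set $\QQ$ of
squarefree integers put
$$
  \Lambda_\QQ(n)=\sum_{q\in\QQ}\frac{\mu(q)}{\phi(q)}c_q(n).
$$
Let $\QQ_1$ consist of all squarefree $q\le R$, and $\QQ_0$ of those $q\le Y'$
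with no prime factor above $Y$.
\end{notation}

\begin{lemma}\label{fourier}
Put $g=\Lambda-\Lambda_{\QQ_1}$. For $X\le x\le X^4$ and real $\theta$,
$$
  \sum_{|n|\le x}g(n)\mathbf e(\theta n)\ll xR^{-1/5}.
$$
\end{lemma}

\begin{proof}
Write $\theta=a/q+\beta$ with $(a,q)=1$, $q\le xR^{-1/2}$ and
$|\beta|\le R^{1/2}/(qx)$. The frequencies $h/r$ occurring in $\Lambda_{\QQ_1}$
are $R^{-2}$-spaced, so all except the one nearest to $\theta$ contribute
$O(R^4)$ in total.

If $q\le R^{1/2}$, the nearest one is $a/q$. By \eqref{qrh} and partial
summation, the sums for $\Lambda$ and $\Lambda_{\QQ_1}$ both equal
$\frac{\mu(q)}{\phi(q)}\sum_{|n|\le x}\mathbf e(\beta n)+O(x^{9/10})$.

If $q>R^{1/2}$, Vinogradov's estimate \cite[Thm.~13.6]{IK} bounds the sum for
$\Lambda$ by a multiple of
$(xq^{-1/2}+x^{4/5}+(xq)^{1/2})\LL^4\ll xR^{-1/5}$. The nearest frequency
contributes $O(\min(x,\|\theta-h/r\|^{-1})/\phi(r))$. This is acceptable if
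$r>R^{1/4}$. It is also acceptable if $r\le R^{1/4}$, since then
$\|\theta-h/r\|\ge1/(2qr)$.
\end{proof}

\begin{lemma}\label{variance}
Under the hypotheses of Lemma~\ref{primes},
$$
  \sum_{(\alpha,b)\in\BB}\Bigl|\sum_{z\in\ZZ}
  (\Lambda-\Lambda_{\QQ_0})(L_z(\alpha,b))\Bigr|^2\ll|\BB|\,|\ZZ|^2\,Y^{-1/3}.
$$
\end{lemma}

\begin{proof}
We have $\Lambda-\Lambda_{\QQ_0}=\Lambda_{\QQ_1\setminus\QQ_0}+g$, and treat the
two summands separately. For two of the forms, $L=Nb+C$ and $L'=N'b+C'$, put
$J=N'C-NC'$. This vanishes only if they are proportional.

{\em The first summand.}
Let $\QQ\subset\QQ_1$. Up to $O(R^4/X)$, the mean of
$\Lambda_\QQ(L)\Lambda_\QQ(L')$ over $\BB$ is
$\sum_{q,q'\in\QQ}\prod_{p\mid qq'}\kappa_p$. According as $p$ divides only $q$,
only $q'$ or both, $\kappa_p$ is the mean over $(\alpha,b)$ modulo $p$ of
$$
  -\frac{c_p(L)}{p-1},\qquad-\frac{c_p(L')}{p-1}\qquad\text{or}\qquad
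  \frac{c_p(L)c_p(L')}{(p-1)^2}.
$$
Each of $L,L'$ is a non-zero polynomial of degree at most 3 modulo $p$, so it
vanishes with probability at most $3/p$. Hence $\kappa_p\ll1/p$ always. It
follows that the mean is at most $\LL^{O(1)}$, and the same holds on any bounded
dilate of $\BB$.

Suppose $p\nmid NN'$ and $J\not\equiv0$ modulo $p$. Then the first two means
vanish. Also $L$ and $L'$ vanish together with probability at most $3/p^2$, so
the third is $O(1/p^2)$. If $J\ne0$, all other primes divide a fixed positive
integer of size $W^{O(1)}$. Every element of $\QQ_1\setminus\QQ_0$ exceeds $Y$,
so for this set and $J\ne0$ the mean is
$$
  \ll Y^{-1/2}\prod_p\bigl(1+3p^{1/2}\max|\kappa_p|\bigr)
  \ll Y^{-1/2}\exp\bigl(O(\sqrt{\log W})\bigr)\ll Y^{-1/3}.
$$
There are $O(|\ZZ|)$ proportional pairs, and they are negligible because
$|\ZZ|\ge Z$.

{\em The second summand.}
Let $g_L$ be the restriction of $g$ to $|n|\le c_0NX^e$, with the constant $c_0$
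so large that $g_L(L)=g(L)$ on $\BB$. After replacing each $g(L)$ by $g_L(L)$ we
may, by positivity, sum over all $b\in\Z$. Only $b\ll X^e$ contribute, so
proportional pairs are again negligible, by the bound $\LL^{O(1)}$ above.

Suppose $J\ne0$, and choose a primitive vector of bounded size at which $J$ does
not vanish. Moving in this direction, partition the range of $\alpha$ into
$O(WX^{\nu-1})$ arithmetic progressions of length $O(X)$ on which $\alpha$ is
constant modulo $N$. On each, $J$ is an integer polynomial of exact degree $e$
in one variable. One such progression contributes
$$
  \sum_\alpha\sum_{b\in\Z}g_L(L)g_{L'}(L')
  =\int_0^1G(N'\theta)\,G'(-N\theta)\,\Phi(\theta)\,d\theta,
$$
where $\Phi(\theta)=\sum_\alpha\mathbf e(-\theta J(\alpha))$ and
$$
  G(\theta)=\sum_{n\equiv C(\alpha)\bmod N}g_L(n)\mathbf e(\theta n),\qquad
  G'(\theta)=\sum_ng_{L'}(n)\mathbf e(\theta n).
$$
Put $x=WX^e$. By Lemma~\ref{fourier}, detecting the congruence with additive
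characters, $G$ and $G'$ are $O(xR^{-1/5})$. By Parseval their mean squares are
$O(x\LL^2)$.

For a large fixed integer $s$ we have $\int_0^1|\Phi|^{2s}\ll X^{2s-e}$. This is
clear for $e=1$. For $e=3$ the integral counts the solutions of
$\sum_{i\le s}(J(x_i)-J(y_i))=0$. The sums $\sum(x_i-y_i)$ and
$\sum(x_i^2-y_i^2)$ take $O(X^3)$ pairs of values, and determine
$\sum(x_i^3-y_i^3)$. Each triple of values occurs $O(X^{2s-6})$ times, by
Vinogradov's mean value theorem \cite[Ch.~7]{Vau}.

H\"older's inequality now bounds the contribution of one progression by a
multiple of
$$
  (xR^{-1/5})^{1/s}\,(x\LL^2)^{1-1/(2s)}\,X^{1-e/(2s)}
  \ll W^2\LL^2R^{-1/(5s)}X^{e+1}.
$$
The pair $L,L'$ therefore contributes $O(|\BB|W^3\LL^2R^{-1/(5s)})$, which is
$O(|\BB|/Y)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{primes}.]
Fix an admissible $(\alpha,b)$. For $p\nmid M'$ let $\rho_p$ be the proportion
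of non-zero $z$ modulo $p$ with $p\mid L_z(\alpha,b)$, so
$\rho_p\le24/(p+1)\le\frac45$. Put $\rho_p=0$ for $p\mid M'$, and
$$
  A_p=\frac{1-p\rho_p}{p-1}\ll\frac1p.
$$
Counting primitive lattice points in residue classes shows that
$|\ZZ|=Z^{2-o(1)}$. It also shows that for squarefree $q\le Y'$ the mean of
$\frac{\mu(q)}{\phi(q)}c_q(L_z)$ over $\ZZ$ is $\prod_{p\mid q}A_p+O(Z^{-1/2})$.

Sum this over $q\in\QQ_0$. By Rankin's trick, dropping the condition $q\le Y'$
from the main term costs at most
$$
  Y'^{-1/\log Y}\prod_{p\le Y}(1+3|A_p|)\ll\exp(-\LL^{1/12})\LL^{O(1)}.
$$
So the mean of $\Lambda_{\QQ_0}(L_z)$ over $\ZZ$ is
$$
  (1+o(1))\prod_{p\le Y}\frac{1-\rho_p}{1-1/p}\gg(\log Y)^{-24}=\LL^{-6}.
$$
By Lemma~\ref{variance}, the mean of $\Lambda(L_z)$ is also $\gg\LL^{-6}$, with
$O(|\BB|Y^{-1/4})$ exceptions. Then $|L_z|$ is prime for $Z^{2-o(1)}$ elements
$z$, and each value is taken $O(Z)$ times.
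\end{proof}

\section{Class groups in the pencil have little 2-torsion}\label{sclass}

Following \cite{BSTTTZ}, we represent each class in $\Gamma_t$ by a short
element whose norm is a square up to sign. We then fix its coordinates and let
$t$ vary, which leads to rational points on a conic. The congruence argument
used to count them is modelled on Heath-Brown's \cite{HB}. We write $\|G\|$ for
the largest absolute value of a coefficient of $G$, and $\tau$ for the divisor
function.

\begin{lemma}\label{conic}
Let $G$ be a primitive integral binary quadratic form of discriminant
$\Delta\ne0$, with $\|G\|\le X^{O(1)}$, and let $h\in\Q^\times$. The number of
primitive $\mathbf x\in\Z^2$ with $\|\mathbf x\|_\infty\le X$ and
$G(\mathbf x)\in h\Q^{\times2}$ is
$$
  \ll\tau(\Delta)^2\,\LL\,\bigl(1+X\|G\|^{-1/2}\bigr).
$$
\end{lemma}

\begin{proof}
We may take $h$ to be a positive squarefree integer, so $G(\mathbf x)=hy^2$ for
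an integer $y>0$. Let $\langle\ ,\ \rangle$ be the symmetric bilinear form with
$\langle\mathbf x,\mathbf x\rangle=G(\mathbf x)$.

Let $p^n\,\|\,\Delta$. Choose integral coordinates in which
$G=ax_1^2+bx_1x_2+cx_2^2$ with $p\nmid a$, and put
$$
  \lambda_\pm=2ax_1+bx_2\pm2y\sqrt{ah}\in\overline\Q_p.
$$
These are integral and $\lambda_+\lambda_-=\Delta x_2^2$. Sort the solutions by
$\min(\ord_p\lambda_+,n)$, which takes at most $2n+1$ values. For two solutions
of the same sort, $p^n$ divides
$$
  \lambda_+\lambda_-'+\lambda_+'\lambda_-
  =8a\bigl(\langle\mathbf x,\mathbf x'\rangle-hyy'\bigr)+2\Delta x_2x_2'.
$$
So the solutions fall into at most $\tau(\Delta)^2$ classes, within each of
which $\Delta$ divides $8(\langle\mathbf x,\mathbf x'\rangle-hyy')$. On the
other hand,
$$
  \langle\mathbf x,\mathbf x'\rangle^2-(hyy')^2
  =\tfrac14\Delta\det(\mathbf x,\mathbf x')^2.
$$
Non-parallel solutions in one class therefore satisfy
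$$
  |\langle\mathbf x,\mathbf x'\rangle+hyy'|\le2\det(\mathbf x,\mathbf x')^2.
$$

The set $G>0$ is covered by at most four sectors of angle less than $\pi$, on
each of which the bilinear form is non-negative. Restrict to one class, one
sector and one of the $O(\LL)$ ranges $\rho\le G(\mathbf x)<2\rho$. Then
$|\det(\mathbf x,\mathbf x')|\gg\sqrt\rho$ for distinct solutions. Factoring $G$
over the complex numbers shows that these solutions lie in two convex sets
containing 0, each of area $O(X\sqrt{\rho/\|G\|})$. Order the solutions in one
of them by angle. Consecutive ones span, with 0, non-overlapping triangles of
area $\gg\sqrt\rho$. So there are $O(1+X\|G\|^{-1/2})$ of them.
\end{proof}

\begin{proof}[Proof of Lemma \ref{class}.]
Let $t$ be typical, and write $K_t=\Q(\theta)$ with $\theta^3+t\theta+t=0$. Let
$d_K$ be the discriminant of $K_t$. The fractional ideal
$\mathfrak j=(1,\theta)$ has norm $1/v$. The index $m$ of
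$\Z+\Z\theta+\Z\theta^2$ in $\mathfrak j^2$ therefore satisfies
$$
  m^2|d_K|=u^2v\,|4u+27v|.
$$
A prime $p>3$ dividing $u$ exactly once is totally ramified, so $p^2\mid d_K$.
As $t$ is typical, it follows that $m\le\LL^{O(1)}$. Also $|d_K|\ll X^4$.

Let $\delta$ represent a class in $\Gamma_t$, with $(\delta)=\mathfrak a^2$. By
Minkowski's theorem there is a non-zero $\gamma\in\mathfrak a^{-1}\mathfrak j$
such that all conjugates of $\delta\gamma^2$ are
$\ll(|d_K|^{1/2}/v)^{2/3}\ll(X\LL)^{2/3}$. The conjugates of $\theta$ and the
inverses of their differences have size at most $\LL^{O(1)}$. Hence
$$
  m^2\delta\gamma^2=hQ(\theta),\qquad Q=ax^2+bx+c,\qquad
  h\|Q\|\le B:=X^{2/3}\LL^{O(1)},
$$
where $h$ is a positive integer and $Q\in\Z[x]$ is primitive. It suffices to
count the triples $(t,h,Q)$ that arise.

The norm of $Q(\theta)$ is $G_Q(u,v)/v^2$, where
$$
  G_Q=c^3v^2+(b^2c-b^3+3abc-2ac^2)uv+a^2(a-b+c)u^2.
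$$
Thus $G_Q(u,v)\in\pm h\Q^{\times2}$. Over any field, the three coefficients of
$G_Q$ vanish together only if $a=b=c=0$. So $G_Q$ is primitive and
$\|G_Q\|\asymp\|Q\|^3$. Its discriminant is
$$
  \Delta_Q=(b^2-4ac)(b^2-bc-ac)^2.
$$

{\em The case $\Delta_Q\ne0$.}
Van der Corput's bound for divisor sums over values of polynomials \cite{vdC}
gives $\sum_{\|Q\|\le x}\tau(\Delta_Q)^2\ll x^3\LL^{O(1)}$ for $x\le B$. By
Lemma~\ref{conic} and dyadic summation, the number of triples is
$$
  \ll\LL\sum_{\|Q\|\le B}\frac B{\|Q\|}\,\tau(\Delta_Q)^2
  \Bigl(1+\frac X{\|Q\|^{3/2}}\Bigr)
  \ll(B^3+XB^{3/2})\LL^{O(1)}\ll X^2\LL^{O(1)}.
$$

{\em The case $b^2=4ac$.}
Here $\pm Q$ is the square of a linear polynomial. Taking norms shows that $h$
is a square, so $\delta$ is in the class of $\pm1$. This contributes $O(X^2)$
classes.

{\em The case $b^2=c(a+b)$.}
Here $Q=\pm(\xi(\xi-\eta)x^2+\xi\eta x+\eta^2)$ for coprime integers $\xi,\eta$
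with $\sigma=\max(|\xi|,|\eta|)\ll B^{1/2}$. We have $G_Q=\pm\ell^2$, where
$$
  \ell=\xi(\xi-\eta)^2u+\eta^3v
$$
is a primitive linear form with $\|\ell\|\asymp\sigma^3$. So $h$ is a square,
and it is enough to count the pairs $(t,Q)$ for which $Q(\theta)$ has even
valuation everywhere. We use the identity
$$
  Q(\theta)\bigl((\xi-\eta)\theta-\eta\bigr)=\pm\theta^3\ell/u.
$$
If $p\nmid uv(4u+27v)$, then $p$ is unramified, $\theta$ is a unit above $p$,
and $(\xi-\eta)\theta-\eta$ is a unit at some prime above $p$. So $\ord_p\ell$
is even. The squarefree part of $\ell(u,v)$ therefore divides the resultant of
$\ell$ and $uv(4u+27v)$.

This resultant vanishes for $O(1)$ pairs $(\xi,\eta)$, which contribute
$O(X^2)$. For any other pair, $\ell(u,v)$ has $O(X^\epsilon(\sigma^3X)^{1/2})$
possible values, and takes each $O(1+X/\sigma^3)$ times. As
$\sigma^3\le X\LL^{O(1)}$, this gives $O(X^{3/2+2\epsilon}\sigma^{-3/2})$ values
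of $t$. The sum over $(\xi,\eta)$ is $O(X^{5/3+3\epsilon})$.
\end{proof}

\section{Expectations}

The conjecture predicts that there are no exceptions in Theorem~\ref{main}, and
that the norm condition in Theorem~\ref{naive} is unnecessary. In both cases the
method runs into a problem about primes.

\begin{remark}\label{every}
For a single curve with $S_3$ acting on its 2-torsion, Lemma~\ref{descent} still
applies, and the size of the auxiliary primes no longer matters. What is missing
is a prime value of one given binary form of degree 24. Lemma~\ref{primes}
supplies such values only on average, so our theorems do not settle the
conjecture for any specified curve.
\end{remark}

\begin{remark}
To treat 100\% of the curves $y^2=x^3+Ax+B$ by naive height with Mestre's
points, one would need prime values of $U^3B^2+V^2A^3$ as $A$ and $B$ vary. For
primes of this shape we know only of Merikoski's conditional result \cite{Mer}.
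The norm condition avoids the problem by providing a twisting parameter that is
linear in $B$.
\end{remark}

\end{document}
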